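\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{corX}[thmX]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}

\title{Betti numbers under small $K$-inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X \dashrightarrow Y$ be a birational map of smooth projective varieties which is an isomorphism in codimension one and satisfies $K_X \ge K_Y$.
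The conjectures of Bondal--Orlov and Kawamata predict that $\Db(Y)$ embeds in $\Db(X)$, and hence that $Y$ has no more cohomology than $X$.
We construct rational sixfolds for which both predictions fail, and we determine exactly which Hodge numbers are monotone under such maps.
We also construct a toric example with $b_6(Y) > b_6(X)$.
Thus Stanley's monotonicity theorem does not extend from convex to star-shaped lattice polyhedra, even when the two polyhedra have the same lattice points.
The main tool is a suspension which makes a $K$-inequality small and shifts the difference of the Hodge diamonds by one step.
\end{abstract}

\maketitle
\tableofcontents

\setlength{\parindent}{0em}
\parskip 0.6em

\section*{Introduction}

\subsection{Canonical divisors and cohomology}

Let $X \dashrightarrow Y$ be a birational map of smooth complex projective varieties, with a common resolution $p : Z \to X$, $q : Z \to Y$.
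Represent $K_X$ and $K_Y$ by the same rational top form.
Following Wang \cite{Wan}, one writes $X \ge_K Y$, and speaks of a \emph{$K$-inequality}, if $p^*K_X - q^*K_Y$ is effective.
If this divisor vanishes, the map is a \emph{$K$-equivalence}.
The second notion controls cohomology very well (see \cite{Bat}, or Theorem~\ref{thm:bat} below):

\begin{thm}[Kontsevich]\label{thm:kon}
$K$-equivalent smooth projective varieties have the same Hodge numbers.
\end{thm}

For a $K$-inequality, Wang showed that good reductions satisfy $|X(\mathbf F_q)| \ge |Y(\mathbf F_q)|$ \cite[Cor.~3.3]{Wan}.
Bondal--Orlov \cite[Conj.~4.4]{BO} and Kawamata \cite{Kaw1}, \cite[Conj.~1.2]{Kaw2} conjectured that there is a fully faithful functor $\Db(Y) \to \Db(X)$.
Such a functor forces an inequality $b(X) \ge b(Y)$ of total Betti numbers.

We call a birational map \emph{small} if it is an isomorphism in codimension one.
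Small $K$-inequalities are the natural generalization of flips, and for the standard flips each individual Hodge number is monotone.
This paper is about the following question.

\begin{quest}\label{q:main}
Let $X \ge_K Y$ be a small $K$-inequality.
Are the Betti and Hodge numbers of $Y$ at most those of $X$?
Is this true at least for toric varieties?
\end{quest}

\subsection{Small $K$-inequalities}

Write $h(X) = \sum h^{p,q}(X) z^p w^q$ for the Hodge polynomial, and put $L = zw$.
The answer to the first half of the question is negative:

\begin{thmX}\label{thm:six}
For every $m \ge 1$ there is a small $K$-inequality $X \ge_K Y$ between smooth projective rational sixfolds such that
\[ h(X) - h(Y) = 4L^2 + (8-m)L^3 + 4L^4. \]
\end{thmX}

\begin{corX}\label{cor:dk}
For $m \ge 17$ these sixfolds satisfy $b(Y) > b(X)$.
In particular there is no fully faithful exact functor $\Db(Y) \to \Db(X)$.
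\end{corX}

Six is the least dimension in which a Hodge number can increase.
In fact we have a complete list of the monotone ones:

\begin{thmX}\label{thm:sharp}
Let $0 \le p,q \le n$.
The inequality $h^{p,q}(X) \ge h^{p,q}(Y)$ holds for all small $K$-inequalities $X \ge_K Y$ of dimension $n$ if and only if
\[ \min(p,\ q,\ n-p,\ n-q) \le 2. \]
For each $n \ge 6$ there is a single example in which all the other inequalities fail.
\end{thmX}

\subsection{Toric varieties}

Let $X$ be a smooth projective toric variety with lattice $N$.
Let $P_X \subset N_\bR$ be the union of the unimodular simplices spanned by the origin and the primitive generators of a cone.
This is a star-shaped lattice polyhedron, and its Ehrhart $h^*$-vector is the list of even Betti numbers of $X$.
A toric $K$-inequality $X \ge_K Y$ is the same thing as an inclusion $P_X \supseteq P_Y$.

Since $b(X)$ is the normalized volume of $P_X$, the total Betti number \emph{is} monotone in this setting.
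When both polyhedra are convex, so is each Betti number, by Stanley's monotonicity theorem \cite{Sta}.
Nevertheless the second half of Question~\ref{q:main} also has a negative answer:

\begin{thmX}\label{thm:toric}
For every $M \ge 3$ there is a small toric $K$-inequality $X \ge_K Y$ between smooth projective toric varieties of dimension $11$ such that
\[ b_6(Y) - b_6(X) = M - 126. \]
\end{thmX}

\begin{corX}\label{cor:ehr}
There are star-shaped lattice polyhedra $Q \subset P \subset \bR^{11}$, each with a unimodular triangulation, such that $Q \cap \bZ^{11} = P \cap \bZ^{11}$ and $h_3^*(Q) > h_3^*(P)$.
\end{corX}

By Theorem~\ref{thm:sharp}, $b_6$ cannot be replaced by a lower Betti number in Theorem~\ref{thm:toric}.

\subsection{Suspension}

All the examples are obtained from $K$-inequalities that contract divisors, by means of the next theorem.
By a \emph{tower} we mean a composite of blow-ups along smooth centres of codimension two.

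\begin{thmX}\label{thm:susp}
Let $V$ be a smooth projective variety, and let
\[ X^+ \to X_0 \to V, \qquad Y^+ \to Y_0 \to V \]
be diagrams of towers.
Suppose that $X_0 \ge_K Y_0$, and that $X^+$ and $Y^+$ are $K$-equivalent, for the birational maps induced over $V$.
Then there are iterated smooth blow-ups $X$ and $Y$ of $V \times \bP^1 \times \bP^1$ such that:
\begin{enumerate}
\item[(i)] $X \dashrightarrow Y$ is a small $K$-inequality $X \ge_K Y$;
\item[(ii)] $h(X) - h(Y) = L\,\big(h(X_0) - h(Y_0)\big)$.
\end{enumerate}
If the towers are toric, then so are $X$, $Y$ and the map between them.
\end{thmX}

The input comes from blowing up the intersections of four divisors in two different ways.
The discrepancies of such blow-ups are given by explicit piecewise linear functions of four variables.
The hypotheses of Theorem~\ref{thm:susp} thereby reduce to one inequality and one identity between these functions (Proposition~\ref{prop:yield}).

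\subsection{Relation with earlier work}

N.~Zhang and S.~Zhang \cite{ZZ} have recently disproved the embedding conjecture in every dimension at least three.
That result is formulated for arbitrary $K$-inequalities, which may contract divisors.
In dimension three its failure cannot be detected by Hodge numbers (see Proposition~\ref{prop:edge}).
Corollary~\ref{cor:dk} shows that the conjecture is not repaired by asking that the map be small, even if one keeps only its numerical consequence.
We do not know of an earlier answer to either half of Question~\ref{q:main}.

The proof of Theorem~\ref{thm:susp} borrows two known ideas: the birational cobordisms of Morelli \cite{Mor} and W\l odarczyk \cite{Wlo}, and Lerman's symplectic cut \cite{Ler}.
See Remark~\ref{rem:cut}.
The positive half of Theorem~\ref{thm:sharp} is a short deduction from Batyrev's formula \cite{Bat}.

Our results have no bearing on the conjecture that $K$-equivalent varieties are derived equivalent, and we do not claim that the maps above are flips of a single extremal ray.
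They are not isomorphisms in codimension two, since $h^{2,2}$ changes.
We do not know whether there are examples with that stronger property.

\subsection{Outline}

Section~\ref{sec:edge} treats the Hodge numbers that are monotone.
Theorem~\ref{thm:susp} is proved in Section~\ref{sec:susp}, and the towers to which we apply it are built in Section~\ref{sec:towers}.
Section~\ref{sec:six} specializes them to a fourfold and proves Theorem~\ref{thm:six}, Corollary~\ref{cor:dk} and Theorem~\ref{thm:sharp}.
Section~\ref{sec:toric} specializes them to a toric ninefold and proves Theorem~\ref{thm:toric} and Corollary~\ref{cor:ehr}.

\subsection{Conventions and notation}

\subsubsection{Varieties}

We work over $\bC$.
Centres of blow-ups are allowed to be disconnected or empty.
If $V'$ is the blow-up of a smooth projective $V$ along a smooth centre $Z$ of codimension $r$, with exceptional divisor $E$, then $K_{V'/V} = (r-1)E$ and
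\begin{equation}\label{eq:blowup}
h(V') = h(V) + (L + \dots + L^{r-1})\, h(Z),
\end{equation}
see \cite[Thm.~7.31]{Voi}.
We write $a_+ = \max(a,0)$, and we often use the identity
\begin{equation}\label{eq:min}
\min(c,a) + \min\big((c-a)_+,\, b\big) = \min(c,\, a+b) \qquad (a,b,c \ge 0).
\end{equation}

\subsubsection{Valuations}

A \emph{valuation} $\nu$ is a nonnegative integer multiple of the order of vanishing along a prime divisor on some smooth model.
If $D$ is a Cartier divisor or an ideal sheaf on a projective model, $\nu(D)$ is computed from local generators at the centre of $\nu$.
We write $A_X(\nu)$ for the log discrepancy over $X$.
Then $X \ge_K Y$ if and only if $A_X(\nu) \le A_Y(\nu)$ for all $\nu$.
For a birational morphism $X \to V$ of smooth projective varieties we have
\[ A_X(\nu) = A_V(\nu) - \nu(K_{X/V}). \]

\section{The edge of the Hodge diamond}\label{sec:edge}

Here we compute the lowest terms of $h(X) - h(Y)$ for a $K$-inequality.
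Proposition~\ref{prop:edge} gives the positive half of Theorem~\ref{thm:sharp}, and also the criterion for smallness that we use in the next section.

\subsection{Batyrev's formula}

For an integer $a \ge 1$ put
\[ \varphi(a) = \frac{1}{1 + L + \dots + L^{a-1}} - 1 \in \bZ[[L]]. \]

\begin{thm}[Batyrev]\label{thm:bat}
Let $Z \to X$ be a birational morphism of smooth projective varieties, and let $\sum_i E_i$ be a simple normal crossing divisor on $Z$ containing the exceptional locus.
Put $a_i = A_X(E_i)$ and $E_I = \bigcap_{i \in I} E_i$, with $E_\varnothing = Z$.
Then
\[ h(X) = \sum_I h(E_I) \prod_{i \in I} \varphi(a_i) \quad\text{in } \bZ[[z,w]]. \]
\end{thm}

This says that the stringy $E$-function of $X$ does not depend on the resolution \cite[Thm.~3.4]{Bat}.
We have rewritten it with closed strata and substituted $(-z,-w)$ for the variables.
Divisors with $a_i = 1$ play no role, as $\varphi(1) = 0$.

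\subsection{Lowest terms}

Let $X \ge_K Y$.
Choose a common resolution $Z$ and a simple normal crossing divisor $\sum_i E_i$ containing both exceptional loci.
Put $a_i = A_X(E_i)$ and $a_i' = A_Y(E_i)$, so that $1 \le a_i \le a'_i$.

\begin{prop}\label{prop:edge}
In this situation:
\begin{enumerate}
\item[(i)] We have
\[ h(X) - h(Y) \equiv L \sum_{a_i = 1 < a_i'} h(E_i) \pmod{L^2}. \]
The map $X \dashrightarrow Y$ is small if and only if $h^{1,1}(X) = h^{1,1}(Y)$.
\item[(ii)] If the map is small, then
\[ h(X) - h(Y) \equiv L^2 \sum_{a_i = 2 < a_i'} h(E_i) \pmod{L^3}. \]
Hence $h^{p,q}(X) \ge h^{p,q}(Y)$ whenever $\min(p,q) \le 2$.
\end{enumerate}
\end{prop}

\begin{proof}
Modulo $L^3$ we have $\varphi(1) = 0$, $\varphi(2) \equiv -L + L^2$, and $\varphi(a) \equiv -L$ for $a \ge 3$.
Subtract the formulas of Theorem~\ref{thm:bat} for $X$ and $Y$.

The terms with $|I| \ge 2$ are divisible by $L^2$, which gives the congruence in (i).
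The divisor $E_i$ appears on $X$ if and only if $a_i = 1$, and on $Y$ if and only if $a'_i = 1$.
So every prime divisor of $Y$ appears on $X$, and the sum in (i) runs over the divisors of $X$ that are contracted.
By the congruence, their number is $h^{1,1}(X) - h^{1,1}(Y)$.

If the map is small, then $\varphi(a_i) \equiv \varphi(a_i')$ modulo $L^2$ for every $i$, and both are divisible by $L$.
The terms with $|I| \ge 2$ therefore cancel modulo $L^3$, and those with $|I| = 1$ give (ii).
\end{proof}

\section{Suspension}\label{sec:susp}

This section proves Theorem~\ref{thm:susp}.
The varieties are defined in Construction~\ref{constr:susp}.
Their log discrepancies and Hodge polynomials are computed in Propositions~\ref{prop:suspA} and~\ref{prop:susph}.

\subsection{The construction}

\begin{constr}\label{constr:susp}
Let $X^+ \to X_0 \to V$ be towers.
Put $\widehat V = V \times \bP^1 \times \bP^1$ and
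\[ \Theta = V \times \bP^1 \times \{0\} \simeq V \times \bP^1. \]
We will only blow up centres contained in the strict transform of $\Theta$, which we continue to call $\Theta$.
Each such blow-up replaces $\Theta$ by its own blow-up along the same centre.
\begin{enumerate}
\item[(a)] For each successive centre $Z$ of $X_0 \to V$, blow up $Z \times \bP^1 \subset \Theta$.
At the end $\Theta \simeq X_0 \times \bP^1$.
\item[(b)] Blow up $X_0 \times \{0\} \subset \Theta$.
This is a divisor in $\Theta$, so $\Theta$ is unchanged.
\item[(c)] For each successive centre $Z$ of $X^+ \to X_0$, blow up $Z \times \bP^1 \subset \Theta$.
\end{enumerate}
The result is a smooth projective variety $X$, which we call the \emph{suspension} of $X^+ \to X_0 \to V$.
In the ambient variety, the centres in (a) and (c) have codimension three and the centre in (b) has codimension two.
\end{constr}

\begin{lem}\label{lem:nbhd}
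At each stage of Construction~\ref{constr:susp}, $\Theta$ has a Zariski open neighbourhood which is the total space of a line bundle on $\Theta$.
Its zero section is $\Theta$, and its projection agrees birationally with the projection $\widehat V \to V \times \bP^1$ to the first two factors.
\end{lem}

\begin{proof}
This is clear at the start.
Suppose that it holds at some stage.
Locally let $\vartheta$ be a fibre coordinate, and let $f_1, \dots, f_r$ be equations of the next centre inside $\Theta$.
The ideal of the centre in the total space is $(f_1, \dots, f_r, \vartheta)$.
The charts of the blow-up on which one of the $f_i$ generates this ideal glue to a line bundle over the blow-up of $\Theta$, with fibre coordinates $\vartheta/f_i$.
Its zero section is the whole strict transform of $\Theta$.
\end{proof}

\subsection{Log discrepancies}

Let $\nu$ be a valuation of the function field of $\widehat V$.
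Through the projections, $\nu$ takes values on divisors and ideals on projective models of $V$ and of $V \times \bP^1$.
Put
\[
\theta = \nu(V \times \bP^1 \times \{0\}), \quad
\ell = \nu(V \times \{0\} \times \bP^1), \quad
\delta = \nu(K_{X_0/V}), \quad
\delta^+ = \nu(K_{X^+/V}).
\]

\begin{prop}\label{prop:suspA}
The suspension $X$ satisfies
\[ A_X(\nu) = A_{\widehat V}(\nu) - 2\min(\theta,\ \delta^+ + \ell) + \min\big(\ell,\ (\theta - \delta)_+\big). \]
\end{prop}

\begin{proof}
Number the blow-ups of Construction~\ref{constr:susp} by $j = 1, 2, \dots$.
Let $m_j$ be the value of $\nu$ on the ideal of the $j$th centre \emph{inside $\Theta$}, where $\Theta$ is regarded as a model of $V \times \bP^1$.
A blow-up in codimension two has discrepancy one, so the $m_j$ add up to $\delta$ over step (a) and to $\delta^+ - \delta$ over step (c).
In step (b) we have $m_j = \ell$.

Let $\theta_j$ be the value of $\nu$ on the divisor $\Theta$ after $j$ blow-ups, so that $\theta_0 = \theta$.
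Let $e_j$ be its value on the $j$th exceptional divisor when that divisor is created.
This is the value on the ideal of the $j$th centre in the ambient variety.
We claim that
\[ e_j = \min(m_j, \theta_{j-1}), \qquad \theta_j = \theta_{j-1} - e_j. \]
If $\theta_{j-1} = 0$, the centre of $\nu$ is not contained in $\Theta$, and $e_j = 0$.
Otherwise it is contained in $\Theta$, and the first equality follows from the description of the ideal in the proof of Lemma~\ref{lem:nbhd}.
The second holds because $\Theta$ has multiplicity one along the centre.

By \eqref{eq:min} and induction, $e_1 + \dots + e_j = \min(\theta,\ m_1 + \dots + m_j)$.
Hence the sum of all the $e_j$ is $\min(\theta, \delta^+ + \ell)$, and the term from step (b) is $\min(\ell, (\theta - \delta)_+)$.
In $\nu(K_{X/\widehat V})$ this term is counted once and every other $e_j$ is counted twice.
\end{proof}

\subsection{Hodge polynomials}

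\begin{prop}\label{prop:susph}
The suspension $X$ satisfies
\[ h(X) = (1+L)^2\, h(X^+) + L\, h(X_0). \]
\end{prop}

\begin{proof}
Let $Z$ run over the centres of $X^+ \to V$.
By \eqref{eq:blowup},
\[ h(X) = (1+L)^2 h(V) + \sum_Z (L + L^2)(1+L)\, h(Z) + L\, h(X_0), \]
while $h(X^+) = h(V) + L \sum_Z h(Z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:susp}}

Let $X$ and $Y$ be the suspensions of the two diagrams.
In Proposition~\ref{prop:suspA}, the numbers $\theta$ and $\ell$ are the same for $X$ and $Y$.
So is $\delta^+$, because $X^+$ and $Y^+$ are $K$-equivalent.
Since $X_0 \ge_K Y_0$, the number $\delta$ is at least as large for $X$ as for $Y$.
The formula is nonincreasing in $\delta$, so $A_X \le A_Y$ and $X \ge_K Y$.

We have $h(X^+) = h(Y^+)$ by Theorem~\ref{thm:kon}, so Proposition~\ref{prop:susph} gives (ii).
By Proposition~\ref{prop:edge}(i), $h(X_0) - h(Y_0)$ is divisible by $L$.
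Thus $h(X) - h(Y)$ is divisible by $L^2$, and the same proposition shows that $X \dashrightarrow Y$ is small.
If the towers are toric, all centres in Construction~\ref{constr:susp} are torus invariant.
\qed

\begin{rem}\label{rem:cut}
Let $\mathbf G_m$ act on the last factor of $\widehat V$, and project $X$ to the middle factor.
The general fibre is a birational cobordism between $V$ and $X^+$ in the sense of \cite{Mor,Wlo}.
The fibre over $0$ is this cobordism cut in two along the intermediate quotient $X_0$, as in \cite{Ler}.
The divisors contracted by $X_0 \dashrightarrow Y_0$ occur in both cobordisms, which explains why the suspended map is small.
\end{rem}

\section{Two towers}\label{sec:towers}

We now produce diagrams satisfying the hypotheses of Theorem~\ref{thm:susp}.
They are defined in Constructions~\ref{constr:Y} and~\ref{constr:X}, and the hypotheses are checked in Proposition~\ref{prop:yield}.

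\subsection{Merging divisors}

Let $V$ be a smooth projective variety with a simple normal crossing divisor, called its \emph{boundary}.
A \emph{part} is a sum of distinct irreducible components of the boundary.

\begin{constr}\label{constr:merge}
Let $A$ and $B$ be parts with no common component.
List the pairs consisting of a component of $A$ and a component of $B$, in any order.
For each pair in turn, blow up the intersection of the two strict transforms.
This gives a tower $\pi : V' \to V$, and the preimage of the boundary again has simple normal crossings.
We say that $\pi$ \emph{merges} $A$ and $B$.
Its \emph{output} is the reduced exceptional divisor $E$, which is a part on $V'$.
\end{constr}

\begin{lem}\label{lem:merge}
Denote strict transforms by a prime.
Then
\[ \pi^*A = A' + E, \qquad \pi^*B = B' + E, \qquad K_{V'/V} = E, \]
and $\pi^*C = C'$ for every other boundary component $C$.
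For every valuation $\nu$,
\[ \nu(E) = \min\big(\nu(A), \nu(B)\big). \]
\end{lem}

\begin{proof}
Each component of each centre lies on exactly two boundary components, one from $A$ and one from $B$.
In particular it is not contained in an earlier exceptional divisor.
The identities between divisors follow by induction on the number of blow-ups.
Each blow-up separates its pair, so $A' \cap B' = \varnothing$.
Hence $\min(\nu(A'), \nu(B')) = 0$, which gives the last formula.
\end{proof}

From now on a part keeps its name under strict transform.
We fix a valuation $\nu$, and call $\nu(A)$ the \emph{value} of $A$ at the current stage.
By the lemma, a merge subtracts the smaller of the two values from both inputs, gives that value to the output, and leaves the values of all other components alone.
The \emph{yield} of a sequence of merges is the sum of the values of its outputs, each taken at the time of its creation.
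The yield equals the value of $\nu$ on the relative canonical divisor of the tower.

\begin{constr}\label{constr:load}
Fix an integer $k \ge 2$.
To \emph{load $A$ with $B$} is to perform $k$ merges as follows.
Put $A_0 = A$, and for $i = 1, \dots, k$ merge $A_{i-1}$ with $B$, calling the output $A_i$.
\end{constr}

\begin{lem}\label{lem:load}
Suppose that $A$ and $B$ have values $a$ and $b$.
Then loading $A$ with $B$ has yield $\min(b, ka)$.
Afterwards $B$ has value $(b - ka)_+$, the sum $A_0 + \dots + A_k$ has value $a$, and $A_k$ has value $\min\big(a, (b - (k-1)a)_+\big)$.
\end{lem}

\begin{proof}
By induction on $i$, the output $A_i$ is created with value $\min(a, (b - (i-1)a)_+)$, and $B$ then has value $(b - ia)_+$.
The yield is the total decrease in the value of $B$.
Each merge transfers value from $A_{i-1}$ to $A_i$, so the value of the sum does not change.
\end{proof}

\subsection{The towers}

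Let $D_1, D_2, D_3, D_4$ be parts on $V$, no two of which have a common component.

\begin{constr}\label{constr:Y}
The tower $Y_0 \to V$ consists of two steps.
\begin{enumerate}
\item[(Y1)] Merge $D_3$ and $D_4$. Let $G$ be the sum of $D_3$ and the output.
\item[(Y2)] Load $D_1$ with $D_2$. Let $U$ be the sum of $D_1$ and the $k$ outputs.
\end{enumerate}
The tower $Y^+ \to Y_0$ consists of two more.
\begin{enumerate}
\item[(Y3)] Merge $G$ and $U$.
\item[(Y4)] Load $G$ with $D_2$.
\end{enumerate}
\end{constr}

\begin{constr}\label{constr:X}
The tower $X_0 \to V$ consists of four steps.
\begin{enumerate}
\item[(X1)] Load $D_3$ with $D_2$. Let $F$ be the last output, and let $H$ be the sum of $D_3$ and the other $k-1$ outputs.
\item[(X2)] Merge $H$ and $D_4$, with output $\overline H$.
\item[(X3)] Merge $F$ and $D_1$, with output $\overline F$.
\item[(X4)] Load $D_1$ with $D_2$. Let $U$ be the sum of $D_1$ and the $k$ outputs.
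\end{enumerate}
The tower $X^+ \to X_0$ consists of two more.
\begin{enumerate}
\item[(X5)] Merge $F + \overline F$ and $D_4$.
\item[(X6)] Merge $H + \overline H$ and $U$.
\end{enumerate}
\end{constr}

\subsection{Comparison of canonical divisors}

Let $s, x, y, t$ be the values of $D_1, D_2, D_3, D_4$ on $V$, in that order.
Put
\[ f = \min\big(y,\ (x - (k-1)y)_+\big), \qquad \mu = \min\big(x,\ k\max(s,y)\big). \]

\begin{prop}\label{prop:yield}
The yields of $Y_0 \to V$ and $X_0 \to V$ are
\begin{align*}
\delta_Y &= \min(x, ks) + \min(y,t),\\
\delta_X &= \mu + \min(y - f,\ t) + \min(f, s),
\end{align*}
and $\delta_X \ge \delta_Y$.
The towers $X^+ \to V$ and $Y^+ \to V$ both have yield
\[ \delta^+ = \mu + \min(y,t) + \min(y,s). \]
Consequently $X_0 \ge_K Y_0$, and $X^+$ is $K$-equivalent to $Y^+$.
\end{prop}

\begin{proof}
Steps (Y1) and (Y2) have yields $\min(y,t)$ and $\min(x,ks)$.
After them $G$, $U$ and $D_2$ have values $y$, $s$ and $(x - ks)_+$.
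So (Y3) has yield $\min(y,s)$, and (Y4) has yield $\min\big((x-ks)_+, k(y-s)_+\big)$.
By \eqref{eq:min}, the yields of (Y2) and (Y4) add up to $\mu$.
This proves the formulas for $Y_0$ and $Y^+$.

Step (X1) has yield $\min(x, ky)$.
After it $F$, $H$ and $D_2$ have values $f$, $y - f$ and $(x - ky)_+$.
The remaining yields are
\begin{align*}
&\text{(X2)}\quad \min(y - f,\ t),
&&\text{(X5)}\quad \min\big(f,\ (t - y + f)_+\big),\\
&\text{(X3)}\quad \min(f,\ s),
&&\text{(X6)}\quad \min\big(y - f,\ (s - f)_+\big),\\
&\text{(X4)}\quad \min\big((x - ky)_+,\ k(s - f)_+\big).
\end{align*}
If $x > ky$ then $f = y$, so we may replace $f$ by $y$ in the yield of (X4).
By \eqref{eq:min}, steps (X1) and (X4) together yield $\mu$.
Likewise (X2) and (X5) together yield $\min(y,t)$, and (X3) and (X6) together yield $\min(y,s)$.
This proves the formulas for $X_0$ and $X^+$.

For the inequality, note that $\min(y-f,t) \ge \min(y,t) - f$.
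Therefore
\[ \delta_X \ge \mu - (f - s)_+ + \min(y,t). \]
If $f \le s$ we are done, since $\mu \ge \min(x, ks)$.
If $f > s$, then $f > 0$, and the definition of $f$ gives $y \ge f$ and $x \ge (k-1)y + f \ge kf$.
Hence $\mu \ge kf$, and
\[ \mu - (f - s) \ge ks + (k-1)(f-s) \ge \min(x, ks). \]
The last assertion follows because $\nu$ was arbitrary.
\end{proof}

\section{The sixfolds}\label{sec:six}

In this section $k = 2$, and the $D_i$ are smooth divisors on a fourfold.
We compute $h(X_0) - h(Y_0)$ by listing the centres, and then suspend.

\subsection{The centres}

Let $S = \bP^1 \times \bP^1$.
Let $\Gamma \subset S$ be the graph of the $m$th power map, and let $\Gamma' = \bP^1 \times \{1\}$.
These are smooth rational curves meeting transversally in $m$ points.
Choose distinct lines $l, l' \subset \bP^2$, and put
\[
V = S \times \bP^2, \quad
D_1 = \Gamma \times \bP^2, \quad
D_2 = S \times l, \quad
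D_3 = S \times l', \quad
D_4 = \Gamma' \times \bP^2.
\]
Write $D_{12}$ and $D_{34}$ for the surfaces $D_1 \cap D_2$ and $D_3 \cap D_4$ in $V$.

\begin{prop}\label{prop:four}
For these data, $h(X_0) - h(Y_0) = 4L(1+L)^2 - mL^2$.
\end{prop}

\begin{proof}
Consider the blow-up of the intersection of two boundary components $A$ and $B$, with exceptional divisor $E$.
Let $C$ and $C'$ be two other components.
The divisors $A$ and $B$ become disjoint.
The surfaces $A \cap C$ and $B \cap C$ do not change, as they meet the centre in Cartier divisors.
The surface $C \cap C'$ is blown up at the points of $A \cap B \cap C \cap C'$.
Finally $E \cap A$ and $E \cap B$ map isomorphically to the centre, and $E \cap C$ is a $\bP^1$-bundle over $A \cap B \cap C$.

It follows that the centres of $Y_0 \to V$ are $D_{34}$, followed by two copies of $D_{12}$ blown up at $m$ points.

For $X_0 \to V$, let $C_1$ and $C_2 = F$ be the outputs of (X1), so that $H = D_3 + C_1$.
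In (X2) we treat $D_3$ before $C_1$.
After (X1), $D_2$ is disjoint from $D_3$ and $C_1$, and $C_2$ is disjoint from $D_3$.
Moreover $C_1 \cap C_2 \simeq S$, and $D_1$ and $D_4$ cut out $\Gamma$ and $\Gamma'$ on it.
The seven centres are therefore as follows, where $U_1$ is the first output of (X4):
\[
\begin{array}{lll}
\text{(X1)} & D_2 \cap D_3 & S,\\
 & D_2 \cap C_1 & S,\\
\text{(X2)} & D_3 \cap D_4 & D_{34},\\
 & C_1 \cap D_4 & \text{a $\bP^1$-bundle over } \Gamma',\\
\text{(X3)} & C_2 \cap D_1 & \text{a $\bP^1$-bundle over $\Gamma$, blown up at $m$ points},\\
\text{(X4)} & D_1 \cap D_2 & D_{12},\\
 & U_1 \cap D_2 & D_{12}.
\end{array}
\]
The $m$ points in the fifth line are $C_1 \cap C_2 \cap D_1 \cap D_4$, and they are blown up by the fourth blow-up.

The surface $S$ and the two $\bP^1$-bundles all have Hodge polynomial $(1+L)^2$.
So \eqref{eq:blowup} gives
\[ h(X_0) - h(Y_0) = L\big(4(1+L)^2 + mL - 2mL\big). \qedhere \]
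\end{proof}

\subsection{Proofs of Theorem~\ref{thm:six} and Corollary~\ref{cor:dk}}

By Proposition~\ref{prop:yield} we may apply Theorem~\ref{thm:susp}.
The resulting sixfolds are birational to $V \times \bP^1 \times \bP^1$, hence rational.
By Proposition~\ref{prop:four},
\[ h(X) - h(Y) = 4L^2(1+L)^2 - mL^3 = 4L^2 + (8 - m)L^3 + 4L^4. \]
This proves Theorem~\ref{thm:six}, and shows that $b(X) - b(Y) = 16 - m$.

Suppose that $\Phi : \Db(Y) \to \Db(X)$ is exact and fully faithful.
By Orlov's theorem \cite[Thm.~5.14]{Huy} it is a Fourier--Mukai functor.
So is its right adjoint $\Psi$, and $\Psi\Phi \simeq \mathrm{id}$.
By the uniqueness of kernels in the same theorem, and the compatibility of cohomological transforms with composition \cite[\S 5.2]{Huy}, the induced maps
\[ H^*(Y,\bQ) \to H^*(X,\bQ) \to H^*(Y,\bQ) \]
compose to the identity.
Hence $b(Y) \le b(X)$, that is, $m \le 16$.
\qed

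\subsection{Proof of Theorem~\ref{thm:sharp}}

If $\min(p,q,n-p,n-q) \le 2$, the inequality follows from Proposition~\ref{prop:edge}(ii) and Serre duality.

Otherwise $n \ge 6$ and $3 \le p, q \le n-3$.
Let $X$ and $Y$ be as in Theorem~\ref{thm:six}, and let $B$ be an abelian variety of dimension $n - 6$.
Then $X \times B \ge_K Y \times B$ is a small $K$-inequality, and
\[
h^{p,q}(X \times B) - h^{p,q}(Y \times B)
= 4h^{p-2,q-2}(B) + (8-m)\,h^{p-3,q-3}(B) + 4h^{p-4,q-4}(B).
\]
Since $h^{p-3,q-3}(B) \ge 1$, this is negative for all such $p$ and $q$ once $m$ is large.
\qed

\section{The toric examples}\label{sec:toric}

Two invariant curves on a smooth toric surface meet at most once, so the example of Section~\ref{sec:six} has no direct toric analogue.
Instead we take $k$ large and let $D_1$ and $D_4$ have many components.
The Betti numbers are then found by counting lattice points (Proposition~\ref{prop:nine}).

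\subsection{Counting lattice points}

Let $X$ be a smooth projective toric variety of dimension $n$, with lattice $N$.
Each $\nu \in N$ defines a valuation.
The function $A_X$ on $N$ is linear on each cone and takes the value $1$ on the primitive generators.
Thus $P_X = \{A_X \le 1\}$, and
\begin{equation}\label{eq:ehrhart}
\sum_{\nu \in N} L^{A_X(\nu)} = \sum_{\sigma} \Big(\frac{L}{1-L}\Big)^{\dim \sigma} = \frac{h(X)}{(1-L)^n},
\end{equation}
where $\sigma$ runs over the cones.
The second equality combines the formula $h(X) = \sum_\sigma (L-1)^{n - \dim\sigma}$ of \cite[\S 4.5]{Ful} with Poincar\'e duality.

Regard $\delta_X$ and $\delta_Y$ of Proposition~\ref{prop:yield} as functions of four nonnegative integers $s,x,y,t$.
They agree when $x = 0$ or $y = 0$, because then $f = 0$ and $\mu = \min(x,ks)$.
Define
\[ g(s,t) = \sum_{x,y \ge 0} \big(L^{x + y - \delta_X} - L^{x + y - \delta_Y}\big) \in \bZ[[L]]. \]

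\begin{lem}\label{lem:g}
With $\lambda = L/(1-L)$, we have
\[
g(s,t) = (k-1)\frac{(t-s)(t-s+1)}{2} + \frac{s(s+1)}{2} + \big((k-1)t - (k-2)s\big)\lambda + k\lambda(1+\lambda).
\]
\end{lem}

\begin{proof}
We use $\sum_{j \ge 0} L^{(j-a)_+} = a + 1 + \lambda$ and $\sum_{j \ge 0} jL^j = \lambda(1+\lambda)$.
Since $x + y - \delta_Y = (x - ks)_+ + (y - t)_+$, the sum for $Y$ equals
\[ (ks + 1 + \lambda)(t + 1 + \lambda). \]
We split the sum for $X$ into three regions.

If $x < (k-1)y$, then $f = 0$ and the exponent is $(y-t)_+$.
There are $(k-1)y$ values of $x$ for each $y$, so this region contributes
\[ (k-1)\Big(\frac{t(t+1)}{2} + t\lambda + \lambda(1+\lambda)\Big). \]

If $(k-1)y \le x \le ky$, then $f = x - (k-1)y$ and $e = y - f$ range independently over the nonnegative integers.
The exponent is $(f - s)_+ + (e - t)_+$, so this region contributes
\[ (s + 1 + \lambda)(t + 1 + \lambda). \]

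If $x > ky$, then $f = y$.
Put $x' = x - ky \ge 1$.
The exponent is $(y - s)_+ + (x' - k(s-y)_+)_+$, so this region contributes
\[ \sum_{y \ge 0} L^{(y-s)_+}\big(k(s-y)_+ + \lambda\big) = k\frac{s(s+1)}{2} + \lambda(s + 1 + \lambda). \]

Adding the three contributions and subtracting the sum for $Y$ gives the formula.
\end{proof}

\subsection{A ninefold}

Let $\Sigma$ be a smooth projective toric surface with $M \ge 3$ rays.
Take $k = 9$ and
\[ V = \bP^5 \times \Sigma \times \bP^1 \times \bP^1, \]
with its toric boundary.
Let $D_1$ and $D_4$ be the pull-backs of the \emph{whole} toric boundaries of $\bP^5$ and $\Sigma$, respectively.
Let $D_2$ and $D_3$ be the pull-backs of the point $0$ from the two copies of $\bP^1$.
The towers of Constructions~\ref{constr:Y} and~\ref{constr:X} are then toric.

\begin{prop}\label{prop:nine}
For these data,
\[ h(X_0) - h(Y_0) \equiv (15 + 8M)L + (126 - M)L^2 \pmod{L^3}. \]
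\end{prop}

\begin{proof}
Write a lattice point of $V$ as $\nu = (\nu', \nu'', i, j)$.
Its values on $D_1, \dots, D_4$ are
\[ s = A_{\bP^5}(\nu'), \qquad x = i_+, \qquad y = j_+, \qquad t = A_\Sigma(\nu''), \]
and $A_V(\nu) = s + t + |i| + |j|$.
We have $A_{X_0} = A_V - \delta_X$ and $A_{Y_0} = A_V - \delta_Y$, and these agree if $i < 0$ or $j < 0$.
So \eqref{eq:ehrhart} gives
\begin{equation}\label{eq:sum}
h(X_0) - h(Y_0) = (1-L)^9 \sum_{s,t \ge 0} \alpha_s \beta_t\, L^{s+t} g(s,t).
\end{equation}
Here $\alpha_s$ counts the $\nu'$ with $A_{\bP^5}(\nu') = s$, and $\beta_t$ counts the $\nu''$ with $A_\Sigma(\nu'') = t$.

Lattice points of log discrepancy one correspond to rays.
Those of log discrepancy two correspond to rays and to two-dimensional cones.
Hence
\[ (\alpha_0, \alpha_1, \alpha_2) = (1, 6, 21), \qquad (\beta_0, \beta_1, \beta_2) = (1, M, 2M). \]
Lemma~\ref{lem:g} with $k = 9$ gives
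\begin{align*}
g(0,0) &= 9L + 18L^2 + \cdots, & g(2,0) &= 11 + \cdots,\\
g(1,0) &= 1 + 2L + \cdots, & g(1,1) &= 1 + \cdots,\\
g(0,1) &= 8 + 17L + \cdots, & g(0,2) &= 24 + \cdots.
\end{align*}
The sum in \eqref{eq:sum} therefore has no constant term.
Its coefficient of $L$ is $9 + 6 + 8M = 15 + 8M$, and its coefficient of $L^2$ is
\[ 18 + 6 \cdot 2 + 17M + 21 \cdot 11 + 6M + 2M \cdot 24 = 261 + 71M. \]
After multiplication by $(1-L)^9$, the coefficient of $L^2$ becomes
\[ 261 + 71M - 9(15 + 8M) = 126 - M. \qedhere \]
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:toric} and Corollary~\ref{cor:ehr}}

By Proposition~\ref{prop:yield} and Theorem~\ref{thm:susp}, the suspensions form a small toric $K$-inequality $X \ge_K Y$ of dimension $11$.
By Proposition~\ref{prop:nine},
\[ h(X) - h(Y) \equiv (15 + 8M)L^2 + (126 - M)L^3 \pmod{L^4}. \]
The cohomology of a smooth projective toric variety is of type $(p,p)$, so $b_6(X) - b_6(Y) = 126 - M$.
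This proves Theorem~\ref{thm:toric}.

For the corollary take $M \ge 127$, $P = P_X$ and $Q = P_Y$.
Then $Q \subset P$ because $A_X \le A_Y$.
The lattice points of each polyhedron are the origin and the primitive generators of the rays.
These are the same for $X$ and $Y$, since the map is small.
By \eqref{eq:ehrhart},
\[ \sum_{r \ge 0} |rP \cap N|\, L^r = \frac{h(X)}{(1-L)^{12}}, \]
and similarly for $Q$.
Hence $h_3^*(Q) - h_3^*(P) = M - 126 > 0$.
\qed

\end{document}
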